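# Validity of the Lagrangian perturbation theory and of cosmological reconstruction in the presence of multi-streaming

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Zeldovich approximation and its higher-order refinements are derived from single-stream equations. For Gaussian initial conditions these equations break down after a time that tends to zero as the volume grows, and the shell-crossed matter then acts on all the rest. Do the approximations nevertheless describe the true dynamics? We prove that they do, for the three-dimensional Vlasov–Poisson system in the cold limit, whenever the r.m.s. linear density contrast $\sigma$ is below an absolute constant. Outside a mean mass fraction $O(e^{-c/\sigma^2})$, the flow remains single-stream and agrees with the optimally truncated Lagrangian series up to an error of the same form. The constants do not depend on the power spectrum, and hence neither on the volume nor on the small-scale cutoff. We also prove that reconstruction by optimal transport, applied to the true density, recovers the deformation of the flow with an error of order $\sigma^3$.

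## I. Introduction

The analytical theory of large-scale structure starts from a Gaussian field of small density fluctuations and expands the motion of matter in powers of that field [2]. In Lagrangian coordinates the first term is the Zeldovich approximation [21], and the following ones make up the Lagrangian perturbation theory [6]. The first two terms are gradients, which is the rationale for reconstructing the early Universe by optimal transport, the Monge–Ampère–Kantorovich (MAK) method [9].

All of this is derived from the Euler–Poisson equations, which hold only until the first shell-crossing. A fluid element with linear density contrast $\delta>0$ collapses by the growth time $1.686/\delta$ [3], and a Gaussian field has arbitrarily high peaks in a large enough volume. Thus, in the limit relevant to cosmology, the equations being expanded hold on no time interval at all. Frisch, Podvigina, Villone and Zheligovsky [10, Sec. V] single out this difficulty. They ask why the perturbation theory survives multi-streaming, and why MAK reconstruction performs so well on simulated data [13].

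The available theorems do not reach this question. Zheligovsky and Frisch [22] proved convergence of the Lagrangian series for a short time, controlled by norms that dominate the supremum of the initial contrast. The cold limit of the Vlasov–Poisson system is justified while the fluid solution stays smooth; see Baradat, Ertzbischoff and Han-Kwan [1]. Rein and Rendall [17] proved global existence for smooth periodic data with velocity dispersion, but without bounds uniform in the dispersion or the volume. Physicists expect the series to be asymptotic, with corrections as small as the collapsed fraction of Press and Schechter [16]. This is supported by formal arguments [20] and by one-dimensional calculations [14, 15].

Here we prove this expectation for the full three-dimensional dynamics, assuming only that the total variance of the linear density contrast is small. The case in which small scales are nonlinear throughout space is not covered.

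The obstacle is that collapsed matter can release a large amount of energy, so that a small mass may travel far and fast. We therefore estimate only its *mass*. The main step shows that a small mass, in arbitrary motion, disturbs only a comparable mass per expansion time. We borrow Lipschitz truncation [4, 12], a logarithmic functional of Crippa and De Lellis [8] (see also [5]), and the decomposition of a Vlasov solution into streams (see [1]). The new ingredients are a weak-type estimate for whole trajectories and a fixed-point construction of the undisturbed flow.

Section II describes the problem and states the main theorem. Section III bounds the Lagrangian series. Section IV contains the estimate over a short time, which is iterated in Section V. Section VI deals with reconstruction, and Section VII with open problems. The weak-type estimate is proved in the Appendix.

## II. The Lagrangian series and the cold limit

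We take the side of the periodic box as the unit of length and work on $\mathbb T=\mathbb R^3/\mathbb Z^3$. Functions on $\mathbb T$ are identified with periodic functions, $|A|$ is Lebesgue measure, and $\mathcal M$ is the Hardy–Littlewood maximal operator. The symbol $\lesssim$ hides an absolute constant. For the standard facts of harmonic analysis we refer to [19].

### A. Equations of motion

As in [10], the background is Einstein–de Sitter, the coordinates are comoving and $\tau$ is the growth time. With $t=\ln\tau$ and a dot for $\partial_t$, particles obey
$$\ddot X+\tfrac12\dot X=\tfrac32\,g(X,t),\qquad g=G*\rho. \tag{1}$$
Here $G$ is the periodic Newton kernel, so that $g$ is the gradient of a periodic function and $\nabla\cdot g=1-\rho$. We have $|D^jG(z)|\lesssim|z|^{-2-j}$ for $j\le2$, where $|z|$ is the distance on $\mathbb T$.

The initial condition is a real trigonometric polynomial of zero mean,
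$$\delta(q)=\sum_k\delta_ke^{2\pi ik\cdot q}=-\nabla^2\varphi_0 .$$
We call it *Gaussian* if the $\delta_k$ are centered and jointly Gaussian, with $\mathbb E\,\delta_k\delta_{k'}$ equal to $P_k$ when $k+k'=0$ and to zero otherwise. We then set
$$\sigma_0^2=\sum_kP_k,\qquad \sigma=\tau\sigma_0 .$$
No estimate will depend on the number or the position of the modes.

### B. The series

For matrices $F$ and $B$ put
$$\mathcal D_FB=\big(\operatorname{tr}(B\operatorname{adj}F),\;F^TB-B^TF\big).$$
Let $X=q+\xi$ be a single-stream flow, $F=I+D\xi$ and $\gamma=\frac23(\ddot\xi+\frac12\dot\xi)$. In Lagrangian coordinates, the equations for the divergence and the curl of $g$ read
$$\mathcal D_FD\gamma=(\det F-1,\,0). \tag{2}$$
Substitute $\xi=\sum_{n\ge1}\tau^n\xi_n$ with $\xi_1=\nabla\varphi_0$. Then $\gamma=\sum b_n\tau^n\xi_n$, where $b_n=n(2n+1)/3$. For $n\ge2$ we obtain
$$\big((b_n-1)\operatorname{tr}D\xi_n,\;b_n(D\xi_n-D\xi_n^T)\big)=R_n. \tag{3}$$
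Here $R_n$ is a sum of bilinear and trilinear expressions in the $D\xi_j$, with indices adding up to $n$ and coefficients $O(b_n)$.

For any periodic $\xi$ and $\gamma$, the first components of both sides of (2) have zero mean, and the second component is the curl of a periodic field. Hence (3) has a unique solution $\xi_n$ of zero mean. The second component of $R_2$ vanishes, so $\xi_2$ is a gradient. We write
$$\bar\xi=\sum_{n\le N}\tau^n\xi_n$$
for the approximation of order $N$, and $\bar\gamma$, $\bar F$, $\bar J=\det\bar F$ for the associated quantities.

### C. Thermal velocities

To follow the motion through shell-crossing, we give the particles a small velocity dispersion. Choose $\tau_0=e^{t_0}$, depending on $\delta$, so small that for $\tau\le\tau_0$ the series converges to a smooth single-stream solution (Sec. III). Let $\chi$ be a smooth probability density, positive exactly on the open unit ball.

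Particles are labeled by $(q,w)$ and have mass $\chi(w)\,dq\,dw$. Until $t_0$, the position $X(q,w,t)$ is given by the series. At $t_0$ the velocity $\dot X$ is increased by $\theta w$, where $0<\theta<1/2$. Afterwards the particles obey (1), with $\rho$ the density of all of them. We call the particles with a given $w$ a *stream*, and write $\xi=X-q$.

This is the cosmological Vlasov–Poisson system with smooth, nonnegative, periodic data of compact support in velocity. By [17] it has a unique global classical solution. In particular, $\rho$, $g$ and their first space derivatives are continuous. The force is not softened. The *cold limit* is $\theta\to0$.

### D. The main result

**Theorem 1.** *There are absolute constants $c,C>0$ with the following property. Let $\delta$ be Gaussian, let $\sigma\le c$ at time $t$, and let $N=\lfloor c/\sigma^2\rfloor$. There is a random variable $\Delta$ with*
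$$\mathbb E\Delta\le Ce^{-c/\sigma^2}$$
*such that, for every realization, every sufficiently small $\theta$ and every stream $w$, there is a set $A\subset\mathbb T$ with $|A|\ge1-\Delta$ and the following properties.*

1. *There is no shell-crossing within $A$: for $q,q'\in A$ and all $t'\le t$,*
$$|\xi(q,w,t')-\xi(q',w,t')|\le\tfrac1{10}|q-q'|.$$
2. *At time $t$, the error $(\xi-\bar\xi,\ \dot\xi-\dot{\bar\xi})$ coincides on $A$ with a function $u\in H^1(\mathbb T)$ such that $\|Du\|_2^2\le\Delta$.*
3. *At time $t$, the true density satisfies $\int_A\min\{1,|\rho(X)\bar J-1|^2\}\,dq\le\Delta$.*
4. *For any other stream $w'$, the particles $(q,w)$ and $(q,w')$ have, at time $t$, positions and velocities within $\theta^{1/2}$ of each other, except for a set of $q$ of measure at most $\Delta$.*

*Moreover, there is an absolute $N_0$ such that for any $N\ge N_0$ and any $\delta$, Gaussian or not, the same conclusions hold with $\Delta=C_N(\tau\|\delta\|_{L^{6N}})^{2N+2}$.*

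Since $\|u(\cdot+y)-u\|_2\le|y|\,\|Du\|_2$, property 2 controls relative displacements and velocities at every separation $y$, in proportion to $|y|$. The statement is thus invariant under a change of the unit of length.

## III. Bounds for the Lagrangian series

We follow the majorant argument of [22], but apply it to the kernels. By (3), $D\xi_n$ is obtained from $R_n/b_n$ by a Fourier multiplier of order zero, bounded uniformly in $n$. By induction,
$$D\xi_n(q)=\sum_{k_1,\dots,k_n}K_n(k_1,\dots,k_n)\,\delta_{k_1}\cdots\delta_{k_n}\,e^{2\pi i(k_1+\dots+k_n)\cdot q},$$
with $\sup|K_n|\le\mu_n$, where $\mu_1=1$ and
$$\mu_n=C\sum_{i+j=n}\mu_i\mu_j+C\sum_{i+j+l=n}\mu_i\mu_j\mu_l .$$
The generating function of the $\mu_n$ solves $\mu=z+C\mu^2+C\mu^3$ and is analytic near $z=0$. Hence $\mu_n\le C^n$.

The degree of $\xi_n$ grows at most linearly in $n$. The series therefore converges with all its derivatives for small $\tau$, and solves (2). This gives $\gamma=g\circ X$ up to a constant vector, which vanishes because both sides have zero mean in $q$.

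In the Gaussian case, Wick's formula shows that $\mathbb E\,\delta_{k_1}\cdots\delta_{k_m}$ is nonnegative, and that for even $m$ its sum over all wave vectors is $(m-1)!!\,\sigma_0^m$. Consequently
$$\big(\mathbb E|D\xi_n(q)|^p\big)^{1/p}\le\big(C\sigma_0\sqrt{np}\big)^n. \tag{4}$$
This follows first for even $p$, and then for all $p\ge2$.

Fix $N$. With a small absolute constant $\eta\le1/2$, to be chosen in Sec. IV, define
$$\beta(q,t)=8\tau\max_{n\le N}\big(\mathcal M|D\xi_n|(q)\big)^{1/n},\qquad S(t)=\int_{\mathbb T}\Big[(\beta/\eta)^{2N+2}+(\beta/\eta)^{6N}\Big]dq .$$
Then $|\{\beta>\eta\}|\le S$, and
$$S(t')\le e^{-(2N+2)(t-t')}S(t)\quad\text{for }t'\le t. \tag{5}$$

The function $W=\sum_{n\le N}n^2\tau^n|D\xi_n|$ dominates $|D\bar\xi|$, $|D\dot{\bar\xi}|$ and $|D\bar\gamma|$ at all times up to $t$. The residual $r=\mathcal D_{\bar F}D\bar\gamma-(\bar J-1,0)$ contains only the orders $N+1$ to $3N$. Since $\tau^n\mathcal M|D\xi_n|\le(\beta/8)^n$, we have, uniformly in $N$,
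$$W\le\mathcal MW\lesssim\beta+\beta^N,\qquad|r|\lesssim\beta^{N+1}+\beta^{3N}. \tag{6}$$

The operator $\mathcal M$ is bounded on $L^p$ uniformly in $p\ge2$. Applying (4) with $p=m/n$ gives
$$\mathbb E\int\beta^m\,dq\le N\big(C\sigma\sqrt m\big)^m\qquad(m\ge2N). \tag{7}$$

Finally, let $\bar m$ be the reciprocal of $\bar J$ after $\bar J$ has been truncated to the interval $[\frac12,2]$. This predicted density is Lipschitz in $q$, and it equals $1/\bar J$ where $\beta\le\eta$.

## IV. Growth of the disturbed mass over a short time

In Sec. IV A we introduce maps that are uniformly Lipschitz and may serve as undisturbed flows. In Sec. IV B we state the estimate. In Secs. IV C and IV D we construct, for each stream, such a map that follows most of the particles exactly. In Sec. IV E we account for the interaction between streams.

### A. Frames

Let $s\in[0,1]$ be a rescaled time, $E=H^1(0,1)$, and $E^*$ the dual Hilbert space. Then $E$ is an algebra, $L^1(0,1)$ embeds in $E^*$, and $\|vf\|_{E^*}\lesssim\|v\|_E\|f\|_{E^*}$. We abbreviate $L^2(\mathbb T;E)$ to $L^2(E)$, and similarly for $E^*$.

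A *frame* is a map $Z(q,s)=q+\zeta(q,s)$ such that $\zeta:\mathbb T\to E$ is Lipschitz with constant $\eta_0$, a small absolute constant. We take $\eta_0$ so small that each $\zeta(\cdot,s)$ is $\frac1{10}$-Lipschitz. Then $Z(\cdot,s)$ is a bi-Lipschitz homeomorphism of $\mathbb T$. From now on $F=DZ$ and $J=\det F\in[\frac12,2]$.

For bounded $\nu(q,s)$, define
$$\mathcal G\nu(q,s)=\int G\big(Z(q,s)-Z(y,s)\big)\,\nu(y,s)\,dy .$$
The computation leading to (2) gives
$$\mathcal D_FD\mathcal G\nu=(J\langle\nu\rangle-\nu,\,0), \tag{8}$$
where $\langle\nu\rangle$ is the mean over $q$.

For $f:\mathbb T\to E^*$, let $f_\varepsilon$ be its convolution with a standard mollifier of radius $\varepsilon$, and put
$$f^\sharp_\varepsilon(q)=\sup_{R\ge\varepsilon}\frac1{R\,|B_R|}\int_{B_R(q)}\|f-f_{B_R(q)}\|_{E^*},\qquad f^\sharp=\sup_{\varepsilon>0}f^\sharp_\varepsilon .$$
Here $f_B$ is the average over the ball $B$. Poincaré's inequality gives $f^\sharp\lesssim\mathcal M\|Df\|_{E^*}$. We also have
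$$\|Df_\varepsilon(q)\|\lesssim f^\sharp_\varepsilon(q),\qquad\|f_\varepsilon(q)-f_\varepsilon(q')\|\lesssim|q-q'|\big(f^\sharp_\varepsilon(q)+f^\sharp_\varepsilon(q')\big). \tag{9}$$
Indeed, $\|Df_\varepsilon\|\lesssim f^\sharp_\varepsilon(q)$ throughout $B_\varepsilon(q)$. When $|q-q'|>\varepsilon$, one compares averages over balls with doubling radii, from $\varepsilon$ up to about $2|q-q'|$.

The following is proved in the Appendix.

**Lemma 2.** *If $\eta_0$ is small enough, then for every frame, every vector field $f\in L^2((0,1);H^1(\mathbb T))$ and every bounded $\nu$, with $M(q)=\int_0^1|\nu(q,s)|\,ds$:*

(a) $\|Df\|_{L^2(E^*)}\lesssim\|\mathcal D_FDf\|_{L^2(E^*)}$;

(b) $\|D\mathcal G\nu\|_{L^2(E^*)}\lesssim\|M\|_2$;

(c) $|\{(\mathcal G\nu)^\sharp>\lambda\}|\lesssim\|M\|_1/\lambda$ *for all $\lambda>0$.*

Part (c) assumes nothing about how the source $\nu$ moves.

We shall also use Kirszbraun's theorem: a Lipschitz map from a subset of $\mathbb T$ to a Hilbert space extends to $\mathbb T$, its constant being multiplied by at most an absolute factor. (Embed $\mathbb T$ in $\mathbb R^6$.)

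### B. Statement of the estimate

The error of a stream is measured by
$$\mathcal E_w(t)=\inf\big\{|B|+\|Du\|_2^2:\ u\in H^1(\mathbb T),\ u=(\xi-\bar\xi,\ \dot\xi-\dot{\bar\xi})\text{ outside }B\big\}.$$
Let $d=|X^w-X^{w'}|+|\dot X^w-\dot X^{w'}|$, where the superscript indicates the stream. The separation of two streams is measured by
$$\Lambda_{ww'}(t)=\int\min\Big\{1,\frac{\ln(1+d/\theta)}{\ln(1/\theta)}\Big\}dq .$$
Thus $|\{d>\theta^{1/2}\}|\le2\Lambda_{ww'}$. Put
$$\mathcal E=\sup_w\mathcal E_w+\sup_{w,w'}\Lambda_{ww'},\qquad\omega=\frac1{\ln(1/\theta)}+\sup_{|q-q'|\le2\theta^{1/2}}|\bar m(q)-\bar m(q')|^2 .$$
The last supremum also extends over all times up to the final one. Clearly $\omega\to0$ as $\theta\to0$. The jump of the velocities at $t_0$ leaves $\mathcal E_w$ unchanged and increases $\Lambda_{ww'}$ by at most $2\omega$. Finally, let $\psi(z)=\min(|z|,z^2)$.

**Proposition 3.** *There are absolute constants $\eta$, $h_0$ and $C_*\ge2$ with the following property. Let $0<h\le h_0$, suppose $t_0\notin(t,t+h)$, and put*
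$$\Gamma=\mathcal E(t)+S(t+h)+\omega .$$
*Then $\mathcal E(t+h)\le C_*\Gamma$. Moreover, for each $w$ there are a frame $Z$, a Lipschitz map $V$ and a set $A$ such that*
$$Z(q,s)=X(q,w,t+hs),\qquad V(q)=\dot X(q,w,t+h)\qquad(q\in A),$$
*and*
$$|A^c|+\|F-\bar F\|^2_{L^2(E)}+\|D(V-\dot{\bar\xi}(t+h))\|_2^2+\sup_s\int\psi(\rho\circ Z-\bar m)\,dq\le C_*\Gamma. \tag{10}$$

The proof occupies the rest of this section. Functions of time are evaluated at $t+hs$. We write $S=S(t+h)$ and $\Sigma=\{\beta(\cdot,t+h)>\eta\}$.

### C. Construction of the frame

Fix $w$, and choose $u$ and $B$ at time $t$ with $|B|+\|Du\|_2^2\lesssim\Gamma$. Let $B_0$ be the union of $B$, $\Sigma$, the set $\{\mathcal M|Du|>\eta\}$ and the non-Lebesgue points of $u$.

We use the pointwise inequality [4]
$$|f(q)-f(q')|\lesssim|q-q'|\big(\mathcal M|Df|(q)+\mathcal M|Df|(q')\big), \tag{11}$$
valid at Lebesgue points. Together with (6), it shows that $(\xi,\dot\xi)$ is $C\eta$-Lipschitz outside $B_0$. Let $(\xi_0,v_0)$ be a Lipschitz extension to $\mathbb T$. Functions that agree on a set have the same gradient almost everywhere on it. Hence, by (6),
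$$|B_0|+\|D(\xi_0-\bar\xi(t))\|_2^2+\|D(v_0-\dot{\bar\xi}(t))\|_2^2\lesssim\Gamma. \tag{12}$$
From here on the constants may depend on $\eta$, but not on $h$.

Given an acceleration $a:\mathbb T\to E^*$, integrate (1) with $a$ in place of $g$. The position and the final velocity are
$$
\begin{aligned}
Z[a]&=q+\xi_0+2(1-e^{-hs/2})v_0+3h\int_0^s\big(1-e^{-h(s-s')/2}\big)a(s')\,ds',\\
V[a]&=e^{-h/2}v_0+\tfrac32h\int_0^1e^{-h(1-s)/2}a(s)\,ds .
\end{aligned}\tag{13}
$$
The integral term of $Z[a]$ maps $E^*$ to $E$ with norm $O(h^2)$. To see this, test its derivative against a function in $L^2(0,1)$ and exchange the integrations. The integral term of $V[a]$ has norm $O(h)$. The same formulas, with $(\bar\xi,\dot{\bar\xi},\bar\gamma)$ in place of $(\xi_0,v_0,a)$, reproduce the approximate flow.

Let $\mathcal K$ be the set of maps $a:\mathbb T\to E^*$ with Lipschitz constant at most $C_1/h$ and with $\sup\|a\|\le C_1\sup|g|$. Here $C_1$ is a large absolute constant, independent of $\eta$. For $a\in\mathcal K$, the Lipschitz constant of $Z[a]-q$ in $E$ is at most $C(\eta+h)$, with $C$ independent of $\eta$. We fix $\eta$, and then take $h_0$ small, so that $Z[a]$ is a frame.

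With the topology of pointwise weak convergence, $\mathcal K$ is convex, compact and metrizable. Convergence in $\mathcal K$ implies uniform convergence of $Z[a]$, and hence of
$$\gamma^a=g\circ Z[a].$$

Fix $\varepsilon>0$. To each $a\in\mathcal K$ associate the set of those $b\in\mathcal K$ such that
$$b=(\gamma^a)_\varepsilon\quad\text{on}\quad A_\varepsilon=\{(\gamma^a)^\sharp_\varepsilon<1/h\}.$$
This set is convex. It is nonempty by (9) and Kirszbraun's theorem, followed by projection onto a ball of $E^*$. The correspondence has a closed graph, because $(\gamma^a)_\varepsilon$ and $(\gamma^a)^\sharp_\varepsilon$ depend continuously on $a$ in the uniform norm and the inequality defining $A_\varepsilon$ is strict.

A correspondence with closed graph and nonempty convex values, from a compact convex subset of a locally convex space to itself, has a fixed point [11]. We thus obtain $a=a^{(\varepsilon)}\in\mathcal K$ such that
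$$a=(\gamma^a)_\varepsilon\quad\text{on }A_\varepsilon. \tag{14}$$

### D. Estimate of the frame

Write $Z=Z[a]$ and $\gamma=\gamma^a$ for this fixed point, and put
$$\kappa[Z]=\int_0^1\!\!\int\psi(\rho\circ Z-\bar m)\,dq\,ds,\qquad y=\kappa[Z]+\|F-\bar F\|^2_{L^2(E)}+S .$$
A change of variables gives $\gamma=\mathcal G(1+\nu)$, where
$$\nu=J\,\rho\circ Z-1=J(\rho\circ Z-\bar m)+(J\bar m-1).$$
The last term is bounded, and it is $O(|F-\bar F|)$ outside $\Sigma$. Let $\nu_1$ be the restriction of $J(\rho\circ Z-\bar m)$ to the set where $|\rho\circ Z-\bar m|>1$, and let $\nu_2=\nu-\nu_1$. Then, on $\mathbb T\times(0,1)$,
$$\|\nu_1\|_1+\|\nu_2\|_2^2\lesssim y .$$

By (8),
$$\mathcal D_FD(\mathcal G1-\bar\gamma)=(J-\bar J,0)-r+(\mathcal D_{\bar F}-\mathcal D_F)D\bar\gamma .$$
By (6), the right-hand side is $O(|F-\bar F|+|r|)$ outside $\Sigma$ and $O((\beta/\eta)^{3N})$ on $\Sigma$. Its squared $L^2$ norm is therefore $O(y)$.

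Apply Lemma 2(a) to $\mathcal G1-\bar\gamma$, Lemma 2(b) to $\nu_2$, and Lemma 2(c) to $\nu_1$. The function $H=(\gamma-\bar\gamma)^\sharp$ then satisfies $H\le H_1+H_2$, with $|\{H_1>\lambda\}|\lesssim y/\lambda$ and $\|H_2\|_2^2\lesssim y$. Consequently
$$|\{H\ge1/(2h)\}|\lesssim hy,\qquad\int\min(H,1/h)^2\,dq\lesssim y/h. \tag{15}$$

Outside $\Sigma$ we have $\bar\gamma^\sharp\le1/(2h)$, by (6), if $h_0$ is small. So $H\ge1/(2h)$ on $A_\varepsilon^c\setminus\Sigma$.

Almost everywhere on $A_\varepsilon$, (9) and (14) give $\|D(a-\bar\gamma)\|\lesssim H+o(1)$ as $\varepsilon\to0$, since $\bar\gamma$ is smooth. Almost everywhere on $\mathbb T$ we have $\|D(a-\bar\gamma)\|\lesssim1/h+W$. Hence $\|D(a-\bar\gamma)\|\lesssim\min(H,1/h)+o(1)$ outside $\Sigma$, and (15) yields
$$|A_\varepsilon^c|+h^2\|D(a-\bar\gamma)\|^2_{L^2(E^*)}\lesssim hy+S+o(1). \tag{16}$$
By (12), (13) and (16),
$$\|F-\bar F\|^2_{L^2(E)}\lesssim\Gamma+h^3y+o(1).$$
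For small $h_0$ this implies $y\lesssim\kappa[Z]+\Gamma+o(1)$.

Now let $\varepsilon\to0$ along a sequence on which $a^{(\varepsilon)}$ converges in $\mathcal K$. From now on $a$ denotes the limit, $Z=Z[a]$ and $V=V[a]$. Since $\rho$ is continuous, $\kappa[Z[a^{(\varepsilon)}]]\to\kappa[Z]$.

Let $A$ be the set of points outside $B_0$ that belong to infinitely many $A_\varepsilon$. For $q\in A$, (14) passes to the limit and gives $a(q)=g\circ Z(q,\cdot)$. So $Z(q,\cdot)$ solves (1) with the initial data of the particle $(q,w)$. As $g$ is Lipschitz in space, it is the trajectory of that particle.

Fatou's lemma and weak lower semicontinuity in (16), together with (12) and (13), give
$$|A^c|+\|F-\bar F\|^2_{L^2(E)}+\|D(V-\dot{\bar\xi}(t+h))\|_2^2\lesssim\Gamma+h\,\kappa[Z]. \tag{17}$$

### E. Interaction between streams

Carry out this construction for every stream, and set
$$\kappa=\sup_{w,s}\int\psi(\rho\circ Z^w-\bar m)\,dq<\infty,\qquad\Gamma'=\Gamma+h\kappa .$$
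We shall show that $\kappa\lesssim\Gamma'$.

First we bound the separation. Write $g=g_1+G*(\rho-3)_+$, where $g_1=G*\min(\rho,3)$. Then $\|Dg_1\|_2\lesssim1$. Since $\bar m\le2$, we also have $\|(\rho-3)_+\|_1\lesssim\kappa$.

Let $k_\theta(z)=|z|^{-2}(\theta+|z|)^{-1}$, so that $\int k_\theta\lesssim\ln(1/\theta)$. The bounds on $G$ and $DG$ give
$$|G(x-z)-G(x'-z)|\lesssim(\theta+|x-x'|)\big(k_\theta(x-z)+k_\theta(x'-z)\big).$$
Using (11) for $g_1$, we obtain
$$\frac{|g(x)-g(x')|}{\theta+|x-x'|}\lesssim\Theta(x)+\Theta(x'),\qquad\Theta=\mathcal M|Dg_1|+k_\theta*(\rho-3)_+,$$
with $\|\Theta\|_1\lesssim1+\kappa\ln(1/\theta)$. By (1),
$$\partial_t\ln(1+d/\theta)\lesssim1+\Theta(X^w)+\Theta(X^{w'}).$$
Integrate this in time and over $A^w\cap A^{w'}$, where the positions are given by frames, whose Jacobians are at least $\frac12$. The remaining labels are controlled by (17). We find
$$\Lambda_{ww'}(t+hs)\lesssim\Gamma'\qquad(0\le s\le1). \tag{18}$$

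Next we bound the density at a fixed $s$. Let $\rho^{w'}$ be the image of Lebesgue measure under $X^{w'}$, let $\tilde\rho^{w'}$ be its image under $Z^{w'}$, and let $m^{w'}=\bar m\circ(Z^{w'})^{-1}$. Split
$$\rho^{w'}-m^w=(\rho^{w'}-\tilde\rho^{w'})+(\tilde\rho^{w'}-m^{w'})+(m^{w'}-m^w).$$

- The first term has total variation at most $2|(A^{w'})^c|\lesssim\Gamma'$.
- The second has squared $L^2$ norm $O(\Gamma')$, by (17).
- The third is bounded. If $q\in A^w\cap A^{w'}$ and $d(q)\le\theta^{1/2}$, then $(Z^{w'})^{-1}(Z^w(q))$ lies within $2\theta^{1/2}$ of $q$, so the square of this term at $Z^w(q)$ is at most $\omega$. By (17) and (18), its squared $L^2$ norm is $O(\Gamma')$.

Let $\phi$ be the continuous function $\rho-m^w$ truncated to $[-1,1]$, and let $\Pi=\int\psi(\rho-m^w)\,dx$. Then $\Pi=\int\phi\,(\rho-m^w)\,dx$ and $\|\phi\|_2^2\le\Pi$. Test the splitting against $\phi$ and average over $w'$, using $\rho=\int\rho^{w'}\chi(w')\,dw'$. This gives
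$$\Pi\lesssim\Gamma'+(\Pi\,\Gamma')^{1/2},$$
whence $\Pi\lesssim\Gamma'$.

Changing variables by $Z^w$, we conclude that $\kappa\lesssim\Gamma+h\kappa$. For small $h_0$ it follows that $\kappa\lesssim\Gamma$. Now (17) gives (10), and (17) and (18) give $\mathcal E(t+h)\lesssim\Gamma$. This proves Proposition 3. $\square$

## V. Validity of the perturbation theory

Each step loses the factor $C_*$. The source $S$, however, grows like $\tau^{2N+2}$, and for large $N$ this is faster. Choose $N_0$ so that
$$C_*e^{-(2N_0+2)h_0}\le\tfrac12,$$
and let $N\ge N_0$. We may assume $\delta\ne0$, so that $S>0$.

Choose times $t=T_0>T_1>T_2>\cdots$ at spacing $h_0$, except for at most one shorter interval, so that $t_0$ is not interior to any interval. Iterating Proposition 3 from $T_n$ gives
$$\sum_{j=0}^n\mathcal E(T_j)\lesssim C_*^n\,\mathcal E(T_n)+\sum_{j=0}^{n-1}C_*^{j+1}\big(S(T_j)+\omega\big).$$
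By (5), $\sum_jC_*^{j+1}S(T_j)\lesssim S(t)$.

At early times the solution is the sum of the series. So $\mathcal E(T_n)\le C(\delta,N)\,e^{(2N+2)T_n}$ for large $n$, independently of $\theta$, and $C_*^n\mathcal E(T_n)\to0$. Fix $n$ so large that this term is below $S(t)$ and that $\xi$ is $\frac1{10}$-Lipschitz on $\mathbb T$ before $T_n$. Then take $\theta$ so small that $C_*^n\omega\le S(t)$.

The sum of the quantities $\Gamma$ over all the steps is now $O(S(t))$. Let $A$ be the intersection of the sets given by Proposition 3. Property 1 of Theorem 1 holds on $A$, because there the motion is always given by a frame. Properties 2 and 3 follow from (10) for the last step, and property 4 from the bound on $\mathcal E(t)$. In all of them
$$\Delta=C\,S(t). \tag{19}$$

In the Gaussian case, (7) gives
$$\mathbb ES\le N\Big[(C\sigma\sqrt N)^{2N+2}+(C\sigma\sqrt N)^{6N}\Big].$$
Take $c$ so small that, for $\sigma\le c$ and $N=\lfloor c/\sigma^2\rfloor$, we have $N\ge N_0$ and $C\sigma\sqrt N\le1/e$. Then $\mathbb ES\le2Ne^{-2N}\le e^{-N}$.

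For general $\delta$, relation (3), Hölder's inequality and the Calderón–Zygmund theorem give $\|D\xi_n\|_{6N/n}\le C_N\|\delta\|_{6N}^n$ for $n\le N$. Hence $S\le C_N(\tau\|\delta\|_{6N})^{2N+2}$ when $\tau\|\delta\|_{6N}\le1$. In the opposite case the assertion is trivial. This completes the proof of Theorem 1. $\square$

In particular, the series is asymptotic to the true motion at every order. Indeed, (4) shows that the terms of orders $n+1$ to $N$ contribute at most $C_n\sigma^{n+1}$ to the r.m.s. gradients. So property 2 holds for the approximation of any fixed order $n$, with $\Delta$ replaced by a random variable of mean at most $C_n\sigma^{2n+2}$. The case $n=1$ justifies the Zeldovich approximation.

The form $e^{-c/\sigma^2}$ cannot be improved. For a single Gaussian plane wave, the linear amplitude exceeds $\frac12$ with probability $e^{-1/(8\sigma^2)}$. The Zeldovich solution is then exact and smooth up to that amplitude, and it violates property 1 unless more than half of the labels are discarded.

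## VI. Cosmological implications

The explanation offered in [10] for the accuracy of MAK reconstruction is that the second-order approximation is a gradient. We now turn this into a statement about the true density, collapsed objects included.

The density $\rho$ at time $t$ is $C^1$. It is also positive, since the map $X(\cdot,0,t)$ has degree one and is therefore onto. By [7], the optimal map from $\rho$ to the uniform density is $\nabla\Psi$, where $\Psi$ is convex and $C^2$, $\Psi-|x|^2/2$ is periodic, and $\det D^2\Psi=\rho$. The MAK method takes $\nabla\Psi$ as the inverse Lagrangian map.

**Theorem 4.** *Let $\delta$ be Gaussian, $\sigma\le c$ and $1\le K\le1/\sigma$. There is a random variable $\Delta'$ with $\mathbb E\Delta'\le C/K$ such that, for every realization, every sufficiently small $\theta$ and every stream,*
$$\big|D^2\Psi(X)-(DX)^{-1}\big|\le K\sigma^3$$
*outside a set of labels of measure at most $\Delta'$. The constants are absolute.*

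By comparison, the error of the Zeldovich approximation starts at order $\sigma^2$.

*Proof.* Take $N=\max(N_0,4)$. Let $Z$ be the frame of the last step at $s=1$, and let $Q=Z^{-1}$. The left-hand side of (10) is $O(S)$. Put
$$e=\|\beta\|_9^3+S^{1/3}.$$
By (7), $\mathbb Ee\lesssim\sigma^3$ and $\mathbb E\|\beta\|_3\lesssim\sigma$.

*A nearby gradient.* Since $D\xi_1$ and $D\xi_2$ are symmetric and $F$ is bounded,
$$|F-F^T|\lesssim\min(1,|F-\bar F|)+\beta^3 .$$
Hence $\|DQ-DQ^T\|_3\lesssim e$. The Helmholtz decomposition provides a periodic function $p$ with $\|I+D^2p-DQ\|_3\lesssim e$. As $|DQ-I|\lesssim\eta_0$, we have $\mathcal M|D^2p|\le C\eta_0$ outside a set of measure $O(e^3)$.

We now use second-order Lipschitz truncation: a function $p\in W^{2,3}(\mathbb T)$ agrees almost everywhere on $\{\mathcal M|D^2p|\le\lambda\}$ with a periodic function whose Hessian is bounded by $C\lambda$. This follows from the pointwise Taylor inequalities of [4] and Whitney's extension theorem (cf. [12]). We are free to take $\eta_0$ as small as needed. After truncating and mollifying $p$, we may therefore assume that it is smooth and that $U=I+D^2p$ satisfies
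$$\tfrac34I\le U\le\tfrac54I,\qquad\|U-DQ\|_3\lesssim e,\qquad\|U-I\|_3\lesssim e+\|\beta\|_3 .$$

By (10), $\int\psi(\rho-\det DQ)\,dx\lesssim S$. Moreover $|\rho^{1/3}-(\det DQ)^{1/3}|^3\lesssim\psi(\rho-\det DQ)$. Thus $f=\rho^{1/3}-(\det U)^{1/3}$ satisfies $\|f\|_3\lesssim e$.

*Comparison.* We slide paraboloids, as in the Aleksandrov–Bakelman–Pucci method (cf. [18]). Let $0<\lambda\le\frac14$, and put
$$v=\Psi-|x|^2/2-p,\qquad T=I+\lambda^{-1}D^2v,\qquad\mathcal C=\{x:T(x)\ge0\}.$$
Minimizing $v(x)+\lambda|x-z|^2/2$ for each $z$ shows that $x\mapsto x+\nabla v/\lambda$ maps $\mathcal C$ onto $\mathbb T$. Hence $\int_{\mathcal C}\det T\ge1$.

We have $D^2\Psi=(U-\lambda I)+\lambda T$. On $\mathcal C$, Minkowski's determinant inequality gives
$$\lambda(\det T)^{1/3}\le\rho^{1/3}-\det(U-\lambda I)^{1/3}\le|f|+\lambda\big(1+C|U-I|\big).$$
The last step holds because the derivative of $\det^{1/3}$ in the direction $I$ is smooth and equals $1$ at multiples of $I$. Therefore $\int_{\mathcal C}(1+|f|/\lambda+C|U-I|)^3\ge1$, which implies
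$$|\mathcal C^c|\lesssim e/\lambda+\|U-I\|_3 .$$

On $\mathcal C$ we also have $\rho-\det(U-\lambda I)\gtrsim\lambda\operatorname{tr}T$. So at points of $\mathcal C$ where $|f|\le\lambda$, we get $\operatorname{tr}T\lesssim1$, and thus $|D^2v|\lesssim\lambda$. Applying Chebyshev's inequality to $f$ and to $U-DQ$, we find that $|D^2\Psi-DQ|\lesssim\lambda$ outside a set of measure $O(e/\lambda+\|\beta\|_3)$.

Finally, $DQ(X)=(DX)^{-1}$ for almost every $q\in A$. Take $\lambda$ to be a small absolute multiple of $K\sigma^3$, and $\Delta'=C(S+e/\lambda+\|\beta\|_3)$. $\square$

## VII. Concluding remarks

We have shown that the small parameter of the perturbation theory is the r.m.s. density contrast, not its supremum. Shell-crossing is allowed, but it changes the predictions only beyond all orders. Of the motion of the disturbed matter, the estimates use nothing except the conservation of its mass.

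This robustness has a price. We do not control unbounded statistics such as $\langle\rho^2\rangle$, to which a small concentrated mass can contribute. The constant $c$ is not numerically realistic. The threshold for $\theta$ depends on the realization and on the box, so the cold limit is taken first. It would be of interest to find the sharp exponent for the shell-crossed mass, and to compare it with the Press–Schechter prediction.

The question raised in [10] has a second part, which remains open. When the total variance is large, nearly all the mass is in collapsed objects, and only the smoothed field is weak. An estimate of the disturbed mass is then of no use. One would have to show that these objects rarely eject matter over large distances.

## Appendix: The field of a small mass in arbitrary motion

We prove Lemma 2.

### 1. Square-integrable sources

Plancherel's theorem holds for functions with values in a Hilbert space. It gives
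$$\|Df\|^2=\|\operatorname{tr}Df\|^2+\tfrac12\|Df-Df^T\|^2$$
in $L^2(E^*)$. This is (a) for $F=I$.

The operator $\mathcal D_F-\mathcal D_I$ multiplies by entries of $F-I$ and $\operatorname{adj}F-I$. For almost every $q$, these have norm $O(\eta_0)$ in $E$, and so act on $E^*$ with norm $O(\eta_0)$. For small $\eta_0$ this term is absorbed, which proves (a).

Part (b) follows from (a) and (8), since $\|\nu(q)\|_{E^*}\lesssim M(q)$ and $\|J(q)\langle\nu\rangle\|_{E^*}\lesssim\|M\|_1$.

### 2. Integrable sources

We make a single Calderón–Zygmund decomposition, of $M$, and use it at all times $s$. We may assume $\|M\|_1<16^{-3}\lambda$, since otherwise (c) is trivial.

There are disjoint dyadic cubes $Q$, with centers $q_Q$ and sides $\ell_Q<\frac1{16}$, such that $M\le\lambda$ almost everywhere outside them and
$$\lambda|Q|<m_Q:=\int_QM\le8\lambda|Q| .$$
For each $s$, let $\nu_0$ equal $\nu$ outside the cubes and the average of $\nu$ on each cube. Then $\int_0^1|\nu_0|\,ds$ is at most $8\lambda$, and its integral over $q$ is at most $\|M\|_1$. By (b),
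$$\|D\mathcal G\nu_0\|^2_{L^2(E^*)}\lesssim\lambda\|M\|_1 .$$

Let $f_Q=\mathcal G\big((\nu-\nu_0)1_Q\big)$. Its source has zero mean at each time, and $Z(\cdot,s)$ is uniformly bi-Lipschitz. Subtract from the kernel its value at $y=q_Q$ and integrate in $s$. This gives
$$\|Df_Q(q)\|_{L^1(0,1)}\lesssim\frac{m_Q\ell_Q}{|q-q_Q|^4}\qquad(|q-q_Q|\ge4\ell_Q).$$
Near the cube, the bound $|G(z)|\lesssim|z|^{-2}$ gives
$$\int_{|q-q_Q|\le8\ell_Q}\|f_Q(q)\|_{L^1(0,1)}\,dq\lesssim m_Q\ell_Q .$$

Let $\phi_Q$ be a cutoff equal to $1$ on $B_{4\ell_Q}(q_Q)$, supported in $B_{8\ell_Q}(q_Q)$, and with gradient $O(1/\ell_Q)$. Then
$$\mathcal G\nu=\mathcal G\nu_0+f_1+f_2,\qquad f_1=\sum_Q\phi_Qf_Q,\qquad f_2=\sum_Q(1-\phi_Q)f_Q .$$
The two bounds above show that $\|Df_2\|_{L^1(\mathbb T;E^*)}\lesssim\sum m_Q\le\|M\|_1$.

Let $\Omega$ be the union of the balls $B_{16\ell_Q}(q_Q)$, so that $|\Omega|\lesssim\|M\|_1/\lambda$. If $q\notin\Omega$ and $B_R(q)$ meets the support of $\phi_Q$, then $8\ell_Q\le R$ and $Q\subset B_{3R}(q)$. Therefore
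$$R^{-4}\int_{B_R(q)}\|f_1\|_{E^*}\lesssim R^{-3}\int_{B_{3R}(q)}M\lesssim\mathcal MM(q).$$
Outside $\Omega$ we have thus obtained
$$(\mathcal G\nu)^\sharp\lesssim\mathcal M\|D\mathcal G\nu_0\|_{E^*}+\mathcal M\|Df_2\|_{E^*}+\mathcal MM .$$
Apply the maximal theorem, in $L^2$ to the first term and in its weak $L^1$ form to the other two. This proves (c). $\square$
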